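\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\w}{\omega}
\newcommand{\1}{{\bf 1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Zpos}{\Z_{\geq0}}
\newcommand{\oH}{\overline{H}}
\newcommand{\spn}[2]{\left\langle\,#1\,\middle|\,#2\,\right\rangle_{\C}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}
\begin{Large}
$C_2$-cofiniteness and strong finite generation\\ of orbifold models
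\end{Large}
\vskip1cm
{\bf Abstract}
\end{center}
\begin{small}
We prove that, for any vertex operator algebra $V$ and any finite automorphism group $G$, the orbifold model $V^G$ is $C_2$-cofinite if and only if $V$ is. Neither simplicity nor CFT type is assumed. In particular, all permutation orbifold models of all $C_2$-cofinite vertex operator algebras are $C_2$-cofinite. We also prove Hilbert's finiteness theorem for vertex algebras: if $V$ is a simple, strongly finitely generated vertex algebra with a grading bounded below, then $V^G$ is strongly finitely generated for every reductive group $G$ of graded automorphisms.
\end{small}

\section{Introduction}
The fixed points $V^G$ of an automorphism group $G$ of a vertex operator algebra $V$ form a subalgebra, called an orbifold model. Basic examples are the permutation orbifold models $(V^{\otimes n})^\Omega$ for $\Omega\subset S_n$. We study which finiteness properties pass from $V$ to $V^G$. Two of them are expressed by Zhu's commutative algebra $R(V)=V/C_2(V)$. The first is $C_2$-cofiniteness, which means that $R(V)$ is finite dimensional and which underlies modular invariance \cite{Zhu}. The second is strong finite generation, which amounts to finite generation of $R(V)$.

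Abe \cite{Abe10} gave a criterion for the $C_2$-cofiniteness of $(V\otimes V)^{S_2}$. He verified it for the minimal Virasoro vertex operator algebras, and later for all simple $C_2$-cofinite $V$ of CFT type \cite{Abe11}. For such $V$, Miyamoto \cite{Mi13} proved that $V^G$ is $C_2$-cofinite when $G$ is finite and solvable; his preprint \cite{Mi18} addresses all finite groups when $V$ is self-dual. Gu and Sun \cite{GS} treat permutation groups of degree at most five. The strongest earlier result known to us is due to Riesen \cite{Ri}. For a simple, strongly finitely generated vertex algebra $V$ of CFT type and a finite group $G$, he proved that $V^G$ is strongly finitely generated and that the associated varieties satisfy $X_{V^G}=X_V/G$. Hence $V^G$ is $C_2$-cofinite if $V$ is.

This leaves two questions. The first is whether any hypothesis on $V$ is needed for $C_2$-cofiniteness. The triplet algebras $\mathcal{W}_{p,q}$, for instance, are $C_2$-cofinite but not simple \cite{TW}. The second is the Hilbert problem for vertex algebras (see \cite{CL}, \cite{LiLin}): if $V$ is simple and strongly finitely generated and $G$ is {\it reductive}, is $V^G$ strongly finitely generated? For infinite $G$ this was known for particular families, such as free field algebras and affine vertex algebras at generic level (\cite{Lin10}, \cite{Lin13}, \cite{CL}).

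We answer both questions. For every vertex operator algebra $V$ and every finite automorphism group $G$, we show that
\[
V^G\text{ is $C_2$-cofinite}\iff V\text{ is $C_2$-cofinite}
\]
(Theorem \ref{thmA}). Here $V$ may have ideals, negative weights and $\dim V_0>1$. We show that the Hilbert problem has an affirmative answer for all reductive groups, and that each isotypic component of $V$ is a strongly finitely generated $V^G$-module (Theorem \ref{thmB}). Finally we prove that $X_{V^G}=X_V/G$ holds for finite $G$ without simplicity (Theorem \ref{thmC}), although $V^G$ may then fail to be strongly finitely generated. Superalgebras are not considered in this article.

Our starting point is an observation of \cite{Ri}. Modulo $V^G_{(-2)}V$, a product of fields with its poles cleared is a polynomial with respect to the simultaneous translation of any $G$-invariant group of the fields. We also take from \cite{Ri} the idea of inserting auxiliary fields to obtain more equations of this kind. For Theorem \ref{thmA} we carry this out on each composition factor of $V$. The group need not act on such a factor, and the auxiliary fields need not produce the vacuum. For Theorem \ref{thmB} no averaging over group elements is available, and the products are in general not polynomials. We use instead the leading coefficient of the translation polynomial, together with Cramer's rule. This shows that each product $\oH$ satisfies, in each variable, a monic equation
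\[
\partial_{z_i}^{\,e}\oH+c_{e-1}\,\partial_{z_i}^{\,e-1}\oH+\cdots+c_0\,\oH=0,\qquad c_j\in R(V^G).
\]
It is a general form of the decoupling relations which Linshaw derived from determinants for free fields \cite{Lin10}.

Section \ref{s2} fixes notation and introduces a filtration on cyclic modules. Section \ref{s3} contains the basic identities. The three theorems are proved in Sections \ref{s4}, \ref{s5} and \ref{s6}. In Section \ref{s7} we give applications, and examples which show the role of the remaining hypotheses.

\section{Preliminaries}\label{s2}
We refer to \cite{LL} for vertex algebras over $\C$ and their modules. We write $Y(a,z)=\sum_n a_{(n)}z^{-n-1}$ and $Da=a_{(-2)}\1$, and recall the commutator formula
\begin{equation}\label{comm}
[a_{(m)},b_{(n)}]=\sum_{i\geq0}\binom{m}{i}(a_{(i)}b)_{(m+n-i)}.
\end{equation}
An ideal of $V$ is a $D$-stable submodule.

We call $V$ {\it graded} if $V=\bigoplus_{d\in\R}V_d$ with $V_d=0$ for $d\ll0$, $\1\in V_0$, and $a_{(n)}V_d\subset V_{d+\wt a-n-1}$ for homogeneous $a$. Graded modules are defined likewise, so their weights are also bounded below. Automorphisms of a graded vertex algebra are assumed to preserve the grading. We say that $V$ is {\it of CFT type} if $V_0=\C\1$ and $V_d=0$ for $d<0$. A {\it vertex operator algebra} is a $\Z$-graded vertex algebra with $\dim V_d<\infty$ and with a Virasoro vector $\w$ such that $L_{-1}=D$ and $L_0$ gives the grading. Its automorphisms fix $\w$.

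For a subalgebra $U\subset V$ and a $V$-module $M$, set
\[
C_2^U(M)=\spn{u_{(-2)}v}{u\in U,\ v\in M},\qquad C_2(U)=C_2^U(U).
\]
The space $C_2^U(M)$ contains $u_{(-n)}v$ for all $n\geq2$. The $(-1)$-product makes $R(U)=U/C_2(U)$ a commutative algebra and $M/C_2^U(M)$ an $R(U)$-module.

Reductive groups may be disconnected, and their actions are assumed rational, that is, $V$ is a sum of finite dimensional algebraic representations. For $U=V^G$ the equivariant projection $V\to U$ commutes with $u_{(n)}$ for $u\in U$. Hence
\begin{equation}\label{incl}
R(U)=(V/C_2^U(V))^G\subset V/C_2^U(V).
\end{equation}

For $t=a^1\otimes\cdots\otimes a^n\in V^{\otimes n}$ and $z=(z_1,\ldots,z_n)$, put
\[
Y(t,z)=Y(a^1,z_1)\cdots Y(a^n,z_n),
\]
and extend linearly in $t$. For $v\in M$, the series $Y(t,z)v$ lies in $M((z_1))\cdots((z_n))$. This is a vector space over the field $\C((z_1))\cdots((z_n))$, so nonzero polynomial factors can be cancelled. The next two lemmas are essentially known (\cite{DM}, \cite{Li03}).

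\begin{lemma}\label{sub}
For $t_1,\ldots,t_l\in V^{\otimes n}$, the tuples $(v_j)\in M^{\oplus l}$ with $\sum_jY(t_j,z)v_j=0$ form a submodule.
\end{lemma}
\begin{proof}
Apply $\prod_i(z_i-w)^NY(c,w)$ to the equation, with $N$ large. Move $Y(c,w)$ to the right by locality, and cancel the polynomial factor.
\end{proof}

\begin{lemma}\label{nondeg}
If $V$ is simple and of countable dimension, then $Y(t,z)\1\neq0$ for every nonzero $t\in V^{\otimes n}$.
\end{lemma}
\begin{proof}
We use induction on $n$, the case $n=1$ being clear. Write $t=\sum_{j=1}^lt_j\otimes b^j$ with the $b^j$ linearly independent and $t_1\neq0$. Suppose $Y(t,z)\1=0$. Since $Y(b,z_n)\1=e^{z_nD}b$, the submodule of Lemma \ref{sub} contains $(D^ib^j)_j$ for all $i\geq0$. Hence it contains $\mathcal{A}\cdot(b^j)_j$, where $\mathcal{A}$ is the algebra generated by $D$ and all $a_{(k)}$. Now $V$ is an irreducible $\mathcal{A}$-module of countable dimension, so ${\rm End}_{\mathcal{A}}V=\C$. The density theorem gives $\mathcal{A}\cdot(b^j)_j=V^{\oplus l}$. Thus $Y(t_1,z)\1=0$, a contradiction.
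\end{proof}

We next introduce a variant of the filtrations of \cite{GN}, \cite{Bu} and \cite{Li05}. Let $V$ be graded, and let $M$ be a graded module generated by a homogeneous vector $m$. For $p\in\Z$ set
\[
F^pM=\spn{a^1_{(-1-n_1)}\cdots a^r_{(-1-n_r)}m}{r\geq0,\ a^i\in V,\ n_i\in\Z,\ \textstyle\sum n_i\geq p}.
\]
These are graded subspaces with union $M$. Put $S=\bigoplus_pF^pM/F^{p+1}M$. The operator $a_{(-1-n)}$ induces an operator $a[n]$ of degree $n$ on $S$. By \eqref{comm} these operators commute, and they generate $S$ from the class of $m$ in degree $0$. We may therefore identify $S$ with the commutative algebra that they generate. Since $a_{(-1-n)}m=0$ for $n\ll0$, we have
\[
a[z]:=\sum_na[n]z^n\in S((z)).
\]

For a graded subspace $W\subset V$, let $J=J(W)=\Sym(\C[\partial]\otimes W)$ be the free commutative differential algebra on $W$. Let $\rho:J\to S((z))$ be the homomorphism of differential algebras with $\rho(x)=x[z]$ for $x\in W$. For $s=x^1\otimes\cdots\otimes x^r\in W^{\otimes r}$ and $k\in\Zpos^r$, put
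\[
s_k=x^1_{(-1-k_1)}\cdots x^r_{(-1-k_r)}\1\in V,\qquad s^{(k)}=\prod_i\frac{\partial^{k_i}x^i}{k_i!}\in J,
\]
and extend linearly in $s$. We call $|k|=\sum k_i$ the {\it order}.

\begin{proposition}\label{filt}
\begin{enumerate}
\item[{\rm(1)}] The operator $(s_k)_{(-1-n)}$ maps $F^pM$ into $F^{p+|k|+n}M$. It induces on $S$ the multiplication by the coefficient of $z^n$ in $\rho(s^{(k)})$.
\item[{\rm(2)}] The map $a\mapsto a[z]$ induces an algebra homomorphism $R(V)\to S((z))$. So if $W$ generates $R(V)$, then the $x[n]$ with $x\in W$ generate $S$.
\item[{\rm(3)}] Let $X\subset X'$ be graded subspaces of $M$. If $X'\cap F^pM\subset X+F^{p+1}M$ for all $p$, then $X=X'$.
\end{enumerate}
\end{proposition}
\begin{proof}
The field $Y(s_k,z)$ is the normally ordered product of the $\partial_z^{k_i}Y(x^i,z)/k_i!$. Its coefficient of $z^n$ is a sum of products of the $x^i_{(-1-n_i)}$ with $\sum n_i=|k|+n$, and the order of the factors is immaterial on $S$. This proves (1). Taking $W=V$ in (1), we get $(a_{(-1)}b)[z]=a[z]b[z]$ and $(a_{(-2)}b)[z]=0$, which is (2).

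For (3) we use the following theorem of Li \cite[Theorem 3.5]{Li05}, valid for any module over any vertex algebra. For each $n\geq2$ there is $p$ such that all vectors $a^1_{(-1-k_1)}\cdots a^r_{(-1-k_r)}v$ with $v\in M$, $k_i\geq0$ and $\sum k_i\geq p$ lie in $C_n(M)=\spn{a_{(-n)}v}{a\in V,v\in M}$. Every element of $F^pM$ is a combination of such vectors, because \eqref{comm} lets us move the operators with $n_i<0$ to the right. The weights of $C_n(M)$ are bounded below by $n$ plus a constant. Hence, for each $d$, we have $M_d\cap F^pM=0$ for large $p$. The hypothesis of (3) gives $X'\subset X+F^pM$ for all $p$, and (3) follows by taking homogeneous components.
\end{proof}

For $M=V$ we always take $m=\1$, so that $a[n]=0$ for $n<0$. Recall that $W$ {\it strongly generates} $V$ if the vectors $s_k$ span $V$. By Proposition \ref{filt}, this holds if and only if $W$ generates $R(V)$.

\section{Identities modulo $C_2^U(M)$}\label{s3}
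In this section a group $G$ acts on $V$, $U=V^G$, and $m$ is a vector in a $V$-module $M$. No action of $G$ on $M$ is required.

Let $E\subset V$ be a finite dimensional $G$-submodule. Choose an even integer $N\geq0$ and an integer $L\geq0$ such that $a_{(i)}b=0$ for $i\geq N$ and $a_{(i)}m=0$ for $i\geq L$, for all $a,b\in E$. For $t\in E^{\otimes n}$ set
\[
X(t,z)=\prod_{i<j}(z_i-z_j)^N\,Y(t,z).
\]
By locality, $X(t,z)$ is unchanged when the tensor factors and the variables are permuted simultaneously. Hence $X(t,z)v\in M[[z]][z_1^{-1},\ldots,z_n^{-1}]$ for every $v\in M$, and
\[
H(t,z):=X(t,z)\1\in V[[z]],\qquad H_m(t,z):=(z_1\cdots z_n)^LX(t,z)m\in M[[z]].
\]
The first series is the case $M=V$, $m=\1$, $L=0$ of the second. A bar denotes the image modulo $C_2^U(M)$.

Let $M(t)$ be the span of the coefficients of $Y(t,z)m$. It is also the span of the coefficients of $H_m(t,z)$, since the polynomial factor can be cancelled modulo any subspace of $M$. In particular, $V(t)$ denotes the span of the coefficients of $H(t,z)$.

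For a nonempty set $I\subset\{1,\ldots,n\}$, put $\partial_I=\sum_{i\in I}\partial_{z_i}$. We call $t$ {\it $I$-invariant} if it is fixed by the diagonal action of $G$ on the positions in $I$. For $M=V$, equation \eqref{pde} below is due to Riesen \cite{Ri}.

\begin{lemma}\label{cluster}
Let $t=s\otimes s'\in E^{\otimes n}$, where $s$ is a $G$-invariant tensor in the positions $I$ and $s'$ occupies the complement $I'$. Put $e=|I|(L+N|I'|)$. Then
\begin{align}
\partial_I^{\,e}\,\oH_m(t,z)&=e!\,\oH(s,z_I)\cdot\oH_m(s',z_{I'}),\label{lead}\\
\partial_I^{\,e+1}\,\oH_m(t,z)&=0.\label{pde}
\end{align}
By linearity, \eqref{pde} holds for every $I$-invariant $t$.
\end{lemma}
\begin{proof}
We first show that, for any tensor $s$ over $E$ and any $v\in M$,
\begin{equation}\label{iter}
X(s,w+z)v=Y(H(s,z),w)v.
\end{equation}
Here $w$ is added to each variable, and we expand in nonnegative powers of the $z_i$. For the empty tensor this is trivial. Let $s=a\otimes\hat s$ and $\hat z=(z_2,z_3,\ldots)$. By induction,
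\[
X(s,(x,w+\hat z))v=\prod_{j\geq2}(x-w-z_j)^N\,Y(a,x)Y(H(\hat s,\hat z),w)v.
\]
Each coefficient in $\hat z$ involves only finitely many coefficients $b$ of $H(\hat s,\hat z)$. For large $l$, associativity gives
\[
\bigl((x-w)^lY(a,x)Y(b,w)v\bigr)\big|_{x=w+z_1}=z_1^l\,Y(Y(a,z_1)b,w)v.
\]
Multiplying by $(x-w)^l$, putting $x=w+z_1$ and dividing by $z_1^l$, we obtain \eqref{iter}.

Now apply \eqref{iter} to each coefficient $v$ of $H_m(s',z_{I'})$. By Taylor's formula,
\[
\sum_{j\geq0}\frac{w^j}{j!}\,\partial_I^{\,j}H_m(t,z)=\Delta(w)\,Y(H(s,z_I),w)\,H_m(s',z_{I'}),
\]
where $\Delta(w)=\prod_{i\in I}(w+z_i)^L\prod_{i\in I,\,j\in I'}(w+z_i-z_j)^N$ is monic of degree $e$ in $w$. Since $s$ is invariant, $H(s,z_I)$ has coefficients in $U$. So the positive powers of $w$ in $Y(H(s,z_I),w)$ contribute nothing modulo $C_2^U(M)$. Comparing the coefficients of $w^e$ and $w^{e+1}$ proves the lemma.
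\end{proof}

In the rest of this section $G$ is finite of order $\nu$. The first lemma below comes from the proof of Noether's bound in \cite{Fo}. The second rests on a classical computation in differential algebra; a nilpotence argument of this kind is also used in \cite{Ri}.

\begin{lemma}\label{noether}
Every tensor in $E^{\otimes\nu}$ is a sum of $I$-invariant tensors, where $I$ runs over the nonempty sets of positions.
\end{lemma}
\begin{proof}
Index the positions by $G$. For $y_g\in E$ we have
\[
\sum_{h\in G}\ \bigotimes_{g\in G}(hg^{-1}y_g-y_g)=0,
\]
because the factor with $g=h$ vanishes. Expand according to the set $I$ of positions at which the first term is chosen. The empty set contributes $\pm\nu\bigotimes_gy_g$, and every other $I$ contributes an $I$-invariant tensor.
\end{proof}

\begin{lemma}\label{nil}
Let $W$ be $G$-stable and $J=J(W)$. Then $(J\cdot\partial J)^{2\nu-1}\subset J\cdot\partial(J^G)$.
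\end{lemma}
\begin{proof}
We compute modulo the differential ideal $J\cdot\partial(J^G)$. Each $y\in J$ is a root of $f(T)=\prod_{g}(T-gy)$, whose coefficients have derivative $0$. Hence $f'(y)\,\partial y\equiv0$. If $f^{(j)}(y)(\partial y)^{2j-1}\equiv0$, then applying $\partial$ and multiplying by $\partial y$ gives $f^{(j+1)}(y)(\partial y)^{2j+1}\equiv0$. For $j=\nu$ we get $(\partial y)^{2\nu-1}\equiv0$. Polarization in $y$ finishes the proof.
\end{proof}

\section{$C_2$-cofiniteness of $V^G$}\label{s4}
The goal of this section is the following theorem.

\begin{theorem}\label{thmA}
Let $V$ be any vertex operator algebra and $G$ a finite automorphism group of $V$. Then $V^G$ is $C_2$-cofinite if and only if $V$ is $C_2$-cofinite.
\end{theorem}

We put $U=V^G$ and $\nu=|G|$. The theorem will be deduced at the end of the section from a statement on irreducible modules.

\begin{proposition}\label{irr}
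Let $V$ be a graded vertex algebra with $\dim R(V)<\infty$, and $G$ a finite automorphism group. Then $\dim M/C_2^U(M)<\infty$ for every graded $V$-module $M$ which is irreducible.
\end{proposition}

Fix a nonzero homogeneous vector $m\in M$, and a finite dimensional graded $G$-submodule $W$ with $V=W+C_2(V)$. We first bound the length of the monomials needed to span $M/C_2^U(M)$.

\begin{lemma}\label{length}
There is an integer $K$ such that $M$ is spanned by $C_2^U(M)$ and the vectors $x^1_{(n_1)}\cdots x^r_{(n_r)}m$ with $r\leq K$, $x^i\in W$ and $n_i\in\Z$.
\end{lemma}
\begin{proof}
We work in the algebra $S$ of Section \ref{s2}. Let $\mathfrak{c}$ be the ideal generated by the coefficients of $z^1$ in the series $\rho(b)$, $b\in J^G$. The space $J^G$ is spanned by the $s^{(k)}$ with $s$ invariant, and for such $s$ we have $s_k\in U$. By Proposition \ref{filt} (1), $\mathfrak{c}$ is graded, and its elements of degree $p$ are represented by vectors of $C_2^U(M)\cap F^pM$.

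Let $\mathfrak{n}_+$ and $\mathfrak{n}_-$ be the ideals generated by the $x[n]$, $x\in W$, with $n>0$ and $n<0$ respectively. Since $\dim R(V)<\infty$, Proposition \ref{filt} (2) shows that $x[z]$ is a root of a nonzero polynomial over $\C$. Modulo any prime ideal of $S$, the series $x[z]$ is therefore a complex number. Hence $x[n]$ is nilpotent for $n\neq0$. The ideal $\mathfrak{n}_-$ is finitely generated, because $x[n]=0$ for $n\ll0$. So $\mathfrak{n}_-$ is nilpotent.

Modulo $\mathfrak{n}_-$, each $\rho(b)$ is a power series, and setting $z=0$ gives an algebra homomorphism $J\to S/\mathfrak{n}_-$. It sends $\partial^nx$ to $n!\,x[n]$, and it sends $\partial(J^G)$ into the image of $\mathfrak{c}$. Lemma \ref{nil} gives $\mathfrak{n}_+^{2\nu-1}\subset\mathfrak{n}_-+\mathfrak{c}$. Therefore $\mathfrak{n}=\mathfrak{n}_++\mathfrak{n}_-$ satisfies $\mathfrak{n}^K\subset\mathfrak{c}$ for some $K$.

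The map $a\mapsto a[0]$ is a surjective homomorphism $R(V)\to S/\mathfrak{n}$, so $S/\mathfrak{n}$ is spanned by the $x[0]$ with $x\in W$. Hence $\mathfrak{n}^j/\mathfrak{n}^{j+1}$ is spanned by products of $j+1$ elements $x[n]$, and $S/\mathfrak{c}$ by products of at most $K$ of them. Proposition \ref{filt} (3) now gives the lemma.
\end{proof}

The next lemma extends the derivative bound of \cite{Ri} from a simple vertex algebra to an irreducible module over any vertex algebra. The division into two cases follows \cite{Ri}.

\begin{lemma}\label{local}
For any $x^1,\ldots,x^r\in V$, the vectors $x^1_{(n_1)}\cdots x^r_{(n_r)}m$ with $n_i\in\Z$ span a finite dimensional subspace of $M/C_2^U(M)$.
\end{lemma}
\begin{proof}
Set
\[
P=\{a\in V\mid Y(a,z)=0\text{ on }M\},\qquad G_0=\{g\in G\mid(1-g)V\subset P\}.
\]
For each $g\notin G_0$ choose $a^g\in V$ with $b^g:=a^g-ga^g\notin P$. Call a pure tensor {\it good} if it has pairwise disjoint sets of positions $B_g$, for $g\notin G_0$, such that $|B_g|=2\nu$ and the factor at each position of $B_g$ is $b^g$.

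Since $M$ is irreducible, Lemma \ref{sub} shows that $Y(b^g,z)v\neq0$ for every $v\neq0$. So we can apply to $m$, one after another, $2\nu$ suitable modes of each $b^g$ and obtain a nonzero vector. This vector generates $M$. Hence $m$ lies in a finite sum of spaces $M(t')$ with $t'$ good. The vectors in the statement then lie in the sum of the corresponding spaces $M(x^1\otimes\cdots\otimes x^r\otimes t')$. It therefore suffices to prove that $\oH_m(t,z)$ is a polynomial for every good $t\in V^{\otimes n}$. Here we take $E$ to contain the factors of $t$ and the $a^g$.

Let $\mathfrak{a}$ be the ideal of all $f\in\C[p_1,\ldots,p_n]$ with $f(\partial_{z_1},\ldots,\partial_{z_n})\oH_m(t,z)=0$. Let $0\neq\xi\in\C^n$, and let $\mu\in\R^n$ be the real or the imaginary part of $\xi$, chosen to be nonzero. We claim that, modulo tensors with a factor in $P\cap E$, the tensor $t$ is a sum of $I$-invariant tensors for sets $I$ with $\sum_{i\in I}\mu_i\neq0$.

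Suppose that $\mu$ has at least $2\nu$ nonzero entries. Then $\nu$ of them have the same sign, and the claim follows from Lemma \ref{noether} applied to these positions.

Otherwise, choose a position $i_0$ with $\mu_{i_0}\neq0$, and positions $i_g\in B_g$ with $\mu_{i_g}=0$. Let $x$ be the factor of $t$ at $i_0$. In the chosen positions, consider
\[
\sum_{h\in G}hx\otimes\bigotimes_{g\notin G_0}(ha^g-ga^g).
\]
On expanding the product, we see that this is a sum of $I$-invariant tensors with $i_0\in I$. For these sets $\sum_{i\in I}\mu_i=\mu_{i_0}\neq0$. On the other hand, the terms with $h\notin G_0$ vanish. Each term with $h\in G_0$ equals $x\otimes\bigotimes_gb^g$ modulo tensors with a factor in $P\cap E$. Since $1\in G_0$, the claim follows.

Tensors with a factor in $P$ have $H_m=0$. By the claim and \eqref{pde}, $\mathfrak{a}$ contains a product of linear forms $\sum_{i\in I}p_i$, none of which vanishes at $\xi$. Thus $\mathfrak{a}$ has no zero outside the origin. By the Nullstellensatz it contains all monomials of large degree, so $\oH_m(t,z)$ is a polynomial.
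\end{proof}

\begin{proof}[Proof of Proposition \ref{irr}]
In Lemma \ref{length} the $x^i$ may be taken from a finite basis of $W$. Apply Lemma \ref{local} to each of the finitely many sequences $(x^1,\ldots,x^r)$.
\end{proof}

We also need a standard finiteness fact, and include its proof because negative weights are allowed.

\begin{lemma}\label{fl}
Let $V$ be a $C_2$-cofinite vertex operator algebra. Let $M=\bigoplus_{d\in\Z}M_d$ be a $V$-module graded by $L_0$, with $\dim M_d<\infty$ and $M_d=0$ for $d\ll0$. Then $M$ has finite length.
\end{lemma}
\begin{proof}
Zhu's algebra $A(V)=V/O(V)$ acts on the lowest weight space of each nonzero subquotient of $M$, and the class $[\w]$ acts by the lowest weight (\cite{Zhu}, \cite{DLM98}). For homogeneous $a$ and $b$, the space $O(V)$ contains $\sum_{i\geq0}\binom{\wt a}{i}a_{(i-2)}b$, which is $a_{(-2)}b$ plus terms of lower weight. Induction on the weight gives $\dim A(V)\leq\dim R(V)$. So $f([\w])=0$ for some nonzero polynomial $f$. Every nonzero subquotient thus has a weight which is a root of $f$. The length of $M$ is at most $\sum_{f(d)=0}\dim M_d$.
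\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Suppose that $V$ is $C_2$-cofinite. By Lemma \ref{fl}, $V$ has a finite composition series as a $V$-module, and its factors are graded by $L_0$. The functor $M\mapsto M/C_2^U(M)$ is right exact, so $V/C_2^U(V)$ is finite dimensional by Proposition \ref{irr}. By \eqref{incl}, so is $R(U)$.

Conversely, suppose that $U$ is $C_2$-cofinite. Then $V$ has finite length as a $U$-module by Lemma \ref{fl}. Proposition \ref{irr}, applied to $U$ and the trivial group, shows that $V/C_2^U(V)$ is finite dimensional. Hence so is its quotient $R(V)$.
\end{proof}

\section{On the finite generation of $V^G$ for reductive $G$}\label{s5}
We now allow $G$ to be infinite. For an irreducible $G$-module $\lambda$, a superscript $\lambda$ denotes the isotypic component.

If $V$ is of CFT type, the sum $\mathfrak{m}$ of its proper graded ideals meets $V_0$ trivially. We call $V/\mathfrak{m}$ the {\it simple quotient} of $V$. It is indeed simple. For if $v\neq0$ in $V/\mathfrak{m}$, some homogeneous polynomial in $D$ and the modes sends the component of $v$ of highest weight to $\1$, and this operator kills the other components.

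\begin{theorem}\label{thmB}
Let $V$ be a strongly finitely generated graded vertex algebra, and $G$ a reductive group acting on $V$ by automorphisms. Assume that either
\begin{enumerate}
\item[{\rm(a)}] $V$ is simple, or
\item[{\rm(b)}] $V$ is of CFT type and $G$ acts faithfully on its simple quotient.
\end{enumerate}
Then $U=V^G$ is strongly finitely generated. Moreover, $V^\lambda/C_2^U(V^\lambda)$ is a finitely generated $R(U)$-module for every $\lambda$.
\end{theorem}

In case (a) we put $\mathfrak{m}=0$ and divide $G$ by the kernel of the action. In both cases $V/\mathfrak{m}$ is then simple and of countable dimension, $G$ acts faithfully on it, and $\mathfrak{m}$ contains every proper graded ideal. We begin by obtaining the vacuum from a determinant.

\begin{lemma}\label{det}
Let $W'\subset V$ be a graded $G$-submodule with $W'\cap\mathfrak{m}=0$ and with a homogeneous basis $e_1,\ldots,e_\ell$. Put
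\[
\delta=\sum_{\pi\in S_\ell}\sgn(\pi)\,e_{\pi(1)}\otimes\cdots\otimes e_{\pi(\ell)}.
\]
Then there are finitely many $G$-invariant tensors of the form $t_\alpha=q_\alpha\otimes\delta$, with $q_\alpha\in V^{\otimes n_\alpha}$, such that $\1\in\sum_\alpha V(t_\alpha)$.
\end{lemma}
\begin{proof}
The space $V(\delta)$ is graded. It is $D$-stable, because $D$ acts on $Y(\delta,z)\1$ as $\sum_i\partial_{z_i}$. By Lemma \ref{nondeg} for $V/\mathfrak{m}$, it is not contained in $\mathfrak{m}$. So the submodule that it generates is a graded ideal, equal to $V$. Hence $\1=\sum_\alpha\gamma_\alpha(q_\alpha\otimes\delta)$ for some tensors $q_\alpha$, where $\gamma_\alpha(t)$ is the coefficient of a fixed monomial in $Y(t,z)\1$.

The maps $\gamma_\alpha$ are equivariant and $\1$ is invariant. We may thus replace each $q_\alpha\otimes\delta$ by its invariant component. This component again lies in $V^{\otimes n_\alpha}\otimes\delta$, since the line $\C\delta$ is $G$-stable.
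\end{proof}

The following lemma is a form of a theorem of Dong, Li and Mason \cite{DLM96}.

\begin{lemma}\label{occur}
Every irreducible $G$-module is isomorphic to a graded submodule $W'\subset V$ with $W'\cap\mathfrak{m}=0$.
\end{lemma}
\begin{proof}
Put $V'=V/\mathfrak{m}$. By the descending chain condition on closed subgroups, $G$ acts faithfully on some finite dimensional graded submodule $W_0\subset V'$. Then $G$ is a closed subgroup of $GL(W_0)$, so every irreducible $G$-module occurs in some $W_0^{\otimes a}\otimes(\det W_0)^{-b}$ with $a,b\geq0$. Lemma \ref{det}, applied to $V'$ and $W_0$, shows that $(\det W_0)^{-1}$ occurs in a tensor power of $V'$. Hence every irreducible module does.

By Lemma \ref{nondeg}, some coefficient of $Y(\cdot,z)\1$ is nonzero on such a submodule of a tensor power. The module therefore occurs in $V'$, and so in some $V'_d$. Lift it to $V_d$ by complete reducibility.
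\end{proof}

The next lemma is the main step.

\begin{lemma}\label{ode}
Let $W_1,\ldots,W_r$ be irreducible $G$-submodules of $V$ and $s\in W_1\otimes\cdots\otimes W_r$. Then there are a finitely generated subalgebra $A\subset R(U)$ and finitely many $v_j\in V(s)$ such that the image of $V(s)$ in $V/C_2^U(V)$ lies in $\sum_jA\cdot\overline{v_j}$.
\end{lemma}
\begin{proof}
For each $i$ choose $W'\cong W_i$ as in Lemma \ref{occur}, and then tensors $t_\alpha=q_\alpha\otimes\delta$ as in Lemma \ref{det}. We define all series $H$ with one space $E$ and one exponent $N$, large enough for all these choices.

Fix $i$, and put $\ell=\dim W'$. Number the positions of $W'^{\otimes(\ell+1)}$ by $0,\ldots,\ell$, and let $\tau_j$ be the transposition of $0$ and $j$. For $x\in W'$ the tensor $(1-\sum_{j=1}^\ell\tau_j)(x\otimes\delta)$ is alternating in $\ell+1$ positions, and hence is zero. This is Cramer's rule:
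\begin{equation}\label{cramer}
x\otimes\delta=\sum_{j=1}^\ell\tau_j(x\otimes\delta).
\end{equation}
The $j$-th summand has $x$ in position $j$ and a copy of $\delta$ in the other positions.

Identify $W_i$ with $W'$ equivariantly. In $s\otimes q_\alpha\otimes\delta$, apply \eqref{cramer} to the $i$-th position of $s$ and the positions of $\delta$. Let $T_{\alpha,j}$ be the set of all positions of $t_\alpha$ except the $j$-th position of $\delta$. Since $q_\alpha\otimes\delta$ is invariant, the $j$-th summand is $(\{i\}\cup T_{\alpha,j})$-invariant. Use variables $z$ for $s$ and $y$ for $t_\alpha$. By \eqref{pde}, the operator
\[
\mathcal{D}_\alpha=\prod_{j=1}^\ell\Bigl(\partial_{z_i}+\sum_{a\in T_{\alpha,j}}\partial_{y_a}\Bigr)^K
\]
kills $\oH(s\otimes t_\alpha,(z,y))$ for large $K$. We take the same $K$ for all $\alpha$.

By \eqref{lead} for the invariant tensor $t_\alpha$, the product $\oH(t_\alpha,y)\cdot\oH(s,z)$ is obtained from $\oH(s\otimes t_\alpha,(z,y))$ by a differential operator with constant coefficients. Such an operator commutes with $\mathcal{D}_\alpha$. Therefore
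\begin{equation}\label{prod}
\mathcal{D}_\alpha\bigl(\oH(t_\alpha,y)\cdot\oH(s,z)\bigr)=0.
\end{equation}

Since $\1\in\sum_\alpha V(t_\alpha)$, there are polynomials $\varphi_\alpha$ with
\[
\sum_\alpha\varphi_\alpha(\partial_y)H(t_\alpha,y)\big|_{y=0}=\1.
\]
Put $e=\ell K$ and write $\mathcal{D}_\alpha=\sum_{j=0}^e\mathcal{D}_{\alpha,j}(\partial_y)\,\partial_{z_i}^j$, so that $\mathcal{D}_{\alpha,e}=1$. Apply $\varphi_\alpha(\partial_y)$ to \eqref{prod}, set $y=0$, and sum over $\alpha$. We get
\[
\sum_{j=0}^ec_j\cdot\partial_{z_i}^j\oH(s,z)=0,\qquad c_j=\sum_\alpha(\varphi_\alpha\mathcal{D}_{\alpha,j})(\partial_y)\,\oH(t_\alpha,y)\big|_{y=0}\in R(U),
\]
and $c_e=1$.

Thus the Taylor coefficients $(\partial_z^k\oH)(s,0)$, $k\in\Zpos^r$, satisfy a monic linear recurrence in each index $k_i$. They span the image of $V(s)$. The lemma follows, with $A$ generated by the $c_j$ for all $i$, and with the finitely many initial values as the $\overline{v_j}$.
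\end{proof}

As in \cite{Lin10}, classical invariant theory reduces the theorem to finitely many tensors $s$. Choose a finite dimensional graded $G$-submodule $W$ which strongly generates $V$. The next lemma uses neither (a) nor (b).

\begin{lemma}\label{weyl}
\begin{enumerate}
\item[{\rm(1)}] There is $r_0$ such that, for every $p\geq0$, the space $U\cap F^pV$ is spanned by the vectors $u^1_{(-1)}\cdots u^l_{(-1)}\1$, where each $u^i$ is of the form $s_k$ with $s\in(W^{\otimes r})^G$, $r\leq r_0$, and the sum of the orders is at least $p$.
\item[{\rm(2)}] For each $\lambda$ there is $r_\lambda$ such that $V^\lambda$ is spanned by the vectors $u_{(-1)}s_k$ with $u\in U$, $s\in(W^{\otimes r})^\lambda$, $r\leq r_\lambda$ and $k\in\Zpos^r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $n=\dim W$ and $J_0=\Sym(\C^n\otimes W)$. By Weyl's polarization theorem \cite{We}, $J=\Sym(\C[\partial]\otimes W)$ is spanned by the images of the equivariant homomorphisms $J_0\to J$ induced by linear maps $\C^n\to\C[\partial]$. (Only partitions with at most $n$ rows occur in the Cauchy decomposition of $J$.) By Hilbert's theorem, $J_0^G$ is a finitely generated algebra and $J_0^\lambda$ is a finitely generated $J_0^G$-module. Hence $J^G$ is generated in polynomial degrees at most some $r_0$, and $J^\lambda$ is generated over $J^G$ in degrees at most some $r_\lambda$.

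The map $J\to S$, $b\mapsto\rho(b)|_{z=0}$, is an equivariant algebra homomorphism. It sends $s^{(k)}$ to the class of $s_k$ in degree $|k|$, and it is surjective by Proposition \ref{filt} (2). So it is surjective on each isotypic component in each degree. Both assertions now follow from Proposition \ref{filt} (1) and (3), with $X'=U\cap F^pV$ and $X'=V^\lambda$ respectively.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Decompose $W$ into irreducible submodules. Each $(W^{\otimes r})^\lambda$ then has a finite basis of tensors $s$ to which Lemma \ref{ode} applies. Since $F^0V=V$, Lemma \ref{weyl} (1) shows that $R(U)$ is generated by the images of finitely many spaces $V(s)\subset U$. By Lemma \ref{ode} and \eqref{incl}, each of these images lies in a finitely generated subalgebra of $R(U)$. So $R(U)$ is finitely generated, and $U$ is strongly finitely generated. The assertion on $V^\lambda$ follows in the same way from Lemma \ref{weyl} (2) and Lemma \ref{ode}.
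\end{proof}

\section{The associated variety of $V^G$}\label{s6}
The associated variety $X_V$ is the spectrum of $R(V)$ modulo its nilradical. For simple $V$ of CFT type, the following theorem is contained in the main result of \cite{Ri}.

\begin{theorem}\label{thmC}
Let $V$ be a strongly finitely generated graded vertex algebra with $V_d=0$ for $d<0$, and $G$ a finite automorphism group. Then every element of the kernel of the natural surjection $R(V^G)\to R(V)^G$ is nilpotent. Hence $X_{V^G}\cong X_V/G$.
\end{theorem}

Put $U=V^G$ and $\nu=|G|$, and take $W$ as in Lemma \ref{weyl}. Let $\chi$ be a $\C$-algebra homomorphism from $R(U)$ to an algebraically closed field $\mathbb{K}$. We also regard $\chi$ as a linear map on $U$. Every prime ideal of $R(U)$ is the kernel of such a $\chi$, so it suffices to show that $\chi$ vanishes on $U\cap C_2(V)$.

\begin{lemma}\label{poly}
For $s\in(W^{\otimes r})^G$, the series $f(z)=\chi(H(s,z))$ is a polynomial.
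\end{lemma}
\begin{proof}
Fix $i\leq r$. Let $h\in\mathbb{K}[p]$ generate the annihilator of $f$, where $p$ acts as $\partial_{z_i}$. Consider $s^{\otimes\nu}$ with blocks of variables $z^1,\ldots,z^\nu$, and let $p_j$ be the derivative in the $i$-th variable of $z^j$. By Lemma \ref{noether} and \eqref{pde}, a power of
\[
\Pi=\prod_{\emptyset\neq I\subset\{1,\ldots,\nu\}}\ \sum_{j\in I}p_j
\]
kills $\oH(s^{\otimes\nu},(z^1,\ldots,z^\nu))$. By repeated use of \eqref{lead}, it kills $f(z^1)\cdots f(z^\nu)$.

The map $\mathbb{K}[[z^1]]\otimes\cdots\otimes\mathbb{K}[[z^\nu]]\to\mathbb{K}[[z^1,\ldots,z^\nu]]$ is injective. So the annihilator of this product in $\mathbb{K}[p_1,\ldots,p_\nu]$ is $(h(p_1),\ldots,h(p_\nu))$. Thus $h(\xi)=0$ implies $\Pi(\xi,\ldots,\xi)=0$, that is, $\xi=0$. Hence $h$ is a nonzero multiple of a power of $p$. As this holds for every $i$, the lemma follows.
\end{proof}

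\begin{proof}[Proof of Theorem \ref{thmC}]
Call {\it generators} the vectors $s_k$, where $s$ runs through homogeneous bases of the spaces $(W^{\otimes r})^G$ with $r\leq r_0$. The coefficient of $z^k$ in $H(s,z)$ has weight $|k|$ plus a constant. So by Lemma \ref{poly}, $\chi$ vanishes on $V(s)$ in all large weights. Since $\wt s_k=\wt s+|k|\geq|k|$, only finitely many generators have $\chi(s_k)\neq0$. Let $\kappa\geq0$ be the least number such that $|k|\leq\kappa\wt s_k$ for all of them. By Lemma \ref{weyl} (1),
\begin{equation}\label{slope}
\chi(U_d\cap F^pV)=0\qquad\text{if }p>\kappa d.
\end{equation}

Suppose $\kappa>0$. Then some generator $u=s_k$ has $\chi(u)\neq0$ and $|k|=\kappa\wt u\geq1$. Put $n=2\nu-1$. Since $s^{(k)}\in J\cdot\partial J$, Lemma \ref{nil} and averaging over $G$ give $(s^{(k)})^n\in J^G\cdot\partial(J^G)$. We take the part of order $n|k|$ of this relation and lift it by Proposition \ref{filt} (1). This gives
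\[
(u_{(-1)})^n\1\in C_2(U)+U\cap F^{n|k|+1}V.
\]
Taking components of weight $n\wt u$ and using \eqref{slope}, we get $\chi(u)^n=0$, a contradiction. Hence $\kappa=0$. By \eqref{slope}, $\chi$ vanishes on $U\cap F^1V$, which contains $U\cap C_2(V)$.
\end{proof}

\section{Applications and examples}\label{s7}
Since $R(V^{\otimes n})\cong R(V)^{\otimes n}$, Theorem \ref{thmA} settles the problem studied in \cite{Abe10} for every degree and with no condition on $V$.

\begin{corollary}\label{perm}
Let $V$ be any vertex operator algebra, $n\geq1$, and $\Omega$ a subgroup of $S_n$. Then $(V^{\otimes n})^\Omega$ is $C_2$-cofinite if and only if $V$ is $C_2$-cofinite.
\end{corollary}

This applies, for example, to the non-simple algebras $\mathcal{W}_{p,q}$ of \cite{TW}. The next statement was proved for generic $k$ in \cite{Lin13}.

\begin{corollary}
Let $\mathfrak{g}$ be a simple Lie algebra and $G\subset\Aut\mathfrak{g}$ a reductive subgroup. Let $V^k(\mathfrak{g})$ be the universal affine vertex algebra and $L_k(\mathfrak{g})$ its simple quotient. Then $L_k(\mathfrak{g})^G$ is strongly finitely generated for all $k\in\C$, and so is $V^k(\mathfrak{g})^G$ for all $k\neq0$.
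\end{corollary}
\begin{proof}
For $k\neq0$, the relation $a_{(1)}b=k(a,b)\1$ shows that $\mathfrak{g}$ embeds in $L_k(\mathfrak{g})$. Apply cases (a) and (b) of Theorem \ref{thmB}.
\end{proof}

The two final examples use the fact that
\[
\Sym^2(\C[\partial]x)/\partial\Sym^2(\C[\partial]x)\cong\C[p_1,p_2]^{S_2}/(p_1+p_2)
\]
is infinite dimensional.

\begin{example}
Theorem \ref{thmA} and Corollary \ref{perm} are false for graded vertex algebras without a Virasoro vector. Let $V$ be the quotient of the commutative vertex algebra $J(\C x)$, with $\wt x=1$, by the differential ideal generated by $x^3$. Then $R(V)=\C[x]/(x^3)$. Put $x^\pm=x\otimes\1\pm\1\otimes x$. In polynomial degrees at most $2$, the algebra $V\otimes V$ agrees with $J(\C x^+\oplus\C x^-)$. The invariants of degree $1$ are $\C[\partial]x^+$. Hence $R((V\otimes V)^{S_2})$ maps linearly onto $\Sym^2(\C[\partial]x^-)/\partial\Sym^2(\C[\partial]x^-)$, and is infinite dimensional.
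\end{example}

\begin{example}
Theorem \ref{thmB} is false without (a) or (b), even for a vertex operator algebra of CFT type and $|G|=2$. Let $V$ be freely generated by a Virasoro vector $\w$ and a primary vector $x$ of weight $2$ with $x_{(n)}x=0$ for $n\geq0$. Let $G$ be generated by $x\mapsto-x$. Denote by $M$ the part of $V$ of degree $2$ in $x$, and put $M'=\sum_{n\geq1}L_{-n}M$. By the Poincar\'e--Birkhoff--Witt theorem,
\[
M/M'\cong\Sym^2(\C[\partial]x)/\partial\Sym^2(\C[\partial]x).
\]
The space $C_2(V^G)\cap M$ is spanned by the vectors $a_{(-2)}v$ and $v_{(-2)}a$, with $a$ in the Virasoro subalgebra and $v\in M$. By normal ordering and skew symmetry these lie in $M'$. If $R(V^G)$ were finitely generated, its part of degree $2$ in $x$ would be a finitely generated $\C[\overline{\w}]$-module. Since $\overline{\w}$ acts as $L_{-2}$, the space $M/M'$ would then be finite dimensional, which it is not.
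\end{example}

\end{document}
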